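\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\bfk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\ft}{\mathfrak t}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\GT}{\mathrm{GT}}
\newcommand{\GRT}{\mathrm{GRT}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\gzeta}{\bar\zeta}

\begin{document}

\title[Renormalized multiple zeta values and associators]{Renormalized multiple zeta values and Drinfeld associators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiple zeta values at non-positive integers are divergent sums, and the quasi-shuffle relation leaves great freedom in renormalizing them. We observe that the truncated sums satisfy a Yang--Baxter equation in which the cutoff is the spectral parameter, and we classify the renormalizations that preserve it. They are in explicit bijection with Drinfeld associators, and so form a torsor under the Grothendieck--Teichm\"uller group. Each of them satisfies the quasi-shuffle relation and determines a solution of the double shuffle relations. We further show that there is one which has rational values, agrees with analytic continuation, and satisfies Kummer congruences in every depth at every prime. For non-positive arguments this answers questions of Guo and Zhang.
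\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The multiple zeta function
\begin{equation}
\zeta(s_1,\dots,s_k)=\sum_{n_1>\cdots>n_k>0}\frac{1}{n_1^{s_1}\cdots n_k^{s_k}}
\label{eq:mzv}
\end{equation}
has a rich theory at positive integers. Its values there, the multiple zeta values (MZVs), satisfy the double shuffle relations~\cite{IKZ,Ra} and are the coefficients of the Knizhnik--Zamolodchikov associator~\cite{Dr}. At non-positive integers the meromorphic continuation gives a value only when $k=1$, or when $k=2$ and $s_1+s_2$ is odd~\cite{AET}.

Guo and Zhang~\cite{GZ} supplied the missing values by the renormalization method of Connes and Kreimer, in such a way that the quasi-shuffle relation holds. Manchon and Paycha~\cite{MP} found different values with the same property. Ebrahimi-Fard, Manchon, Singer and Zhao~\cite{EMSZ} then showed that all such renormalizations form a torsor under a large infinite dimensional group. The shuffle relation cannot be used to choose among them, since it conflicts with the quasi-shuffle relation already at $(0,0)$~\cite{EMS}. Guo and Zhang asked how the double shuffle relations extend to renormalized MZVs, whether these values are connected with rational associators and with Racinet's scheme DMR, and whether they satisfy congruences of Kummer type. Congruences for another family of values were obtained by Furusho, Komori, Matsumoto and Tsumura~\cite{FKMT}.

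In this paper we find a second relation that renormalization can preserve, and we show that it leads exactly to associators. Let $X=e^x$ and $Y=e^y$ be noncommuting variables and put $\eta_a=(\ad x)^a(Y-1)/a!$. We encode a family of values $\gzeta(-a_1,\dots,-a_k)$, $a_i\geq0$, in the series
\begin{equation}
\Theta(X,Y)=1+\sum_{k\geq1}\ \sum_{a_1,\dots,a_k\geq0}\gzeta(-a_1,\dots,-a_k)\,\eta_{a_1}\cdots\eta_{a_k}.
\label{eq:theta}
\end{equation}
For the sums~(\ref{eq:mzv}) truncated at $n_1\leq N$, this series is a word in $X^{\pm1}$ and $Y$. Substituting suitable braids for $X$ and $Y$, one obtains braids $S_1(N)$ and $S_2(N)$ with
$$S_1(M)\,S_2(M+N)\,S_1(N)=S_2(N)\,S_1(M+N)\,S_2(M)$$
(Proposition~\ref{pp:spectral}). A renormalization stands in for the limit $N\to\infty$, so we ask it to satisfy $S_1S_2S_1=S_2S_1S_2$. We also prescribe the values $\gzeta(0,\dots,0)$ that the quasi-shuffle relation derives from $\zeta(0)=-1/2$. We call such a family a {\bf Yang--Baxter renormalization}. Our main result, Theorem~\ref{thm:main}, states the following.
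\begin{itemize}
\item Yang--Baxter renormalizations are in bijection with Drinfeld associators $\Phi$. The bijection is given by
\begin{equation}
\Phi\big(-\log X,\ \Theta\log(XY^{-1})\,\Theta^{-1}\big)=\Theta\,(XY^{-1})^{-1/2}X^{1/2}.
\label{eq:fe}
\end{equation}
If $\gzeta(0)$ is $(\lambda-1)/2$ instead, with $\lambda$ invertible, then the solutions correspond to the elements $(\lambda,f)$ of the Grothendieck--Teichm\"uller group.
\item The quasi-shuffle relation and the equalities $\gzeta(-a)=\zeta(-a)$ are consequences. Agreement with analytic continuation in depth two means exactly that the odd zeta values of $\Phi$ vanish.
\item There is a Yang--Baxter renormalization with rational values which agrees with analytic continuation and satisfies Kummer congruences in all depths at all primes.
\end{itemize}

Eq.~(\ref{eq:fe}) can be read as a functional equation between non-positive and positive arguments. For the Knizhnik--Zamolodchikov associator its depth one part is Euler's formula $\zeta(1-n)=2(n-1)!\,\zeta(n)/(2\pi i)^n$ for even $n\geq2$. Every associator satisfies the regularized double shuffle relations by a theorem of Furusho~\cite{Fu}, so Eq.~(\ref{eq:fe}) embeds the Yang--Baxter renormalizations in DMR. It is in this form that the double shuffle relations extend to non-positive arguments.

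The remaining freedom is known precisely. The Deligne--Drinfeld conjecture, recently proved in~\cite{OA} (see also~\cite{Hi,Wi}), says that the Lie algebra of the group $\GRT_1$ is free on one generator in each odd degree $\geq3$. With Brown's theorem~\cite{Br}, it shows that the group which permutes our renormalizations simply transitively is the unipotent radical of the motivic Galois group of mixed Tate motives over $\ZZ$. Our proofs use these results only for the Kummer congruences.

Several ingredients have precedents. Infinite products like our truncated words solve the linear equation for dynamical twists of Arnaudon, Buffenoir, Ragoucy and Roche~\cite{ABRR}. Enriquez and Etingof~\cite{EE} used an associator to quantize the Alekseev--Meinrenken dynamical $r$-matrix, which is essentially the generating function of the $\zeta(-a)$. Our passage from $\Phi$ to $\Theta$ is in the same spirit and follows quickly from Drinfeld's braid representations. The main work lies in the converse. Descriptions of the Grothendieck--Teichm\"uller group by automorphisms of braid groups~\cite{Dr,LS} start from conjugates of powers of the generators and impose all the braid relations. Here we assume no conjugacy and impose a single relation, and we have to recover the pentagon and the hexagons from it. Measures attached to the Galois action on the fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ were studied by Wojtkowiak~\cite{Wo}. Our point is that one rational series can be made to yield such measures at all primes.

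Section~\ref{sec:setup} recalls the background and Section~\ref{sec:trunc} treats the truncated sums. The main theorem is stated in Section~\ref{sec:main}, and its two longer parts are proved in Sections~\ref{sec:proof} and~\ref{sec:kummer}. We do not treat arguments of mixed sign, and we do not decide whether every point of DMR is an associator. The renormalization with Kummer congruences is obtained by successive approximation, and we have closed formulas for it only in depths one and two.

\section{The algebraic setup}
\label{sec:setup}

Throughout, $\bfk$ is a commutative $\QQ$-algebra.

\subsection{Generating series and quasi-shuffles}

Let $\cA=\bfk\langle\langle x,y\rangle\rangle$, with $x,y$ primitive and of degree one. Put
$$X=e^x,\quad Y=e^y,\quad \eta=Y-1,\quad \partial=\ad x,\quad \eta_a=\partial^a\eta/a!.$$
Let $U\subset\QQ\langle x,y\rangle$ be the subalgebra generated by the $\partial^ay$, $a\geq0$. By Lazard elimination it is free on these elements, and it is the enveloping algebra of the Lie ideal generated by $y$. Let $\cU\subset\cA$ be the completion of $U\otimes\bfk$. It contains every group-like series that becomes $1$ at $y=0$.

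The $\eta_a$ are also free topological generators of $\cU$. So Eq.~(\ref{eq:theta}) identifies $\bfk$-valued families $\gzeta$ with elements $\Theta\in\cU$ of constant term $1$. We have
$$\Delta(\eta_a)=\eta_a\otimes1+1\otimes\eta_a+\sum_{b+c=a}\eta_b\otimes\eta_c,$$
which is the coproduct dual to the quasi-shuffle product. Hence $\gzeta$ satisfies the quasi-shuffle relation if and only if $\Theta$ is group-like.

\subsection{Braids and associators}

For a finite set $L$ of strands, the Lie algebra $\ft_L$ has generators $t_{ij}=t_{ji}$, for $i\neq j$ in $L$, and relations $[t_{ij},t_{kl}]=0=[t_{ij},t_{ik}+t_{jk}]$ for distinct indices. For disjoint subsets we write $t_{I,J}=\sum_{i\in I,j\in J}t_{ij}$, and we denote unions by juxtaposition. Deleting a strand and replacing a strand by a set of strands (cabling) are homomorphisms. The kernel of the deletion of $j$ is the free Lie algebra on the $t_{ij}$, $i\neq j$. The sum of all the generators is central.

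For $\mu\in\bfk^\times$, let $M_\mu(\bfk)$ be the set of group-like series $\Phi(A,B)$ without linear terms such that $\Phi(B,A)=\Phi(A,B)^{-1}$ and
\begin{gather}
e^{\mu A/2}\Phi(C,A)\,e^{\mu C/2}\Phi(B,C)\,e^{\mu B/2}\Phi(A,B)=1\qquad(A+B+C=0),
\label{eq:hex}\\
\Phi(t_{1,2},t_{2,34})\Phi(t_{12,3},t_{3,4})=\Phi(t_{2,3},t_{3,4})\Phi(t_{1,23},t_{23,4})\Phi(t_{1,2},t_{2,3}).\notag
\end{gather}
An {\bf associator} is an element of $M_1(\bfk)$. It is {\bf even} if $\Phi(-A,-B)=\Phi(A,B)$. For $n\geq2$, let $\grt(n)$ be the space of rational Lie polynomials $\varphi$ of degree $n$ with
\begin{gather}
\varphi(A,B)+\varphi(B,A)=0,\qquad \varphi(A,B)+\varphi(B,C)+\varphi(C,A)=0,
\label{eq:grt1}\\
\varphi(t_{1,2},t_{2,34})+\varphi(t_{12,3},t_{3,4})=\varphi(t_{2,3},t_{3,4})+\varphi(t_{1,23},t_{23,4})+\varphi(t_{1,2},t_{2,3}),
\label{eq:grt2}
\end{gather}
where again $A+B+C=0$. These are the graded pieces of the Lie algebra of the pro-unipotent group $\GRT_1$ \cite[Proposition 5.7]{Dr}.

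Let $\sigma_0,\sigma_1,\sigma_2$ be the Artin generators of the braid group on the strands $0,1,2,3$, and put
$$X_1=\sigma_0^2,\qquad X_2=\sigma_1X_1\sigma_1,\qquad X_3=\sigma_2X_2\sigma_2.$$
The $X_j$ commute with each other. For $i=1,2$, the braid $\sigma_i$ commutes with $X_iX_{i+1}$ and with $X_j$, $j\neq i,i+1$. The group generated by $X_1,\sigma_1,\sigma_2$ is an extension of the symmetric group $\Sigma_3$ by the pure braid group. Let $\cB$ be its group algebra over $\bfk$, completed at the kernel of the map to $\bfk[\Sigma_3]$. Write $\ft=\ft_{0123}$, write $s_i$ for the transposition $(i,i+1)$, and put $d_j=\sum_{i<j}t_{ij}$. By Kohno's theorem~\cite{Ko}, the associated graded algebra of $\cB$ is $(U\ft\otimes\bfk)\rtimes\Sigma_3$. The leading terms of $\sigma_i$, $\log\sigma_i^2$ and $\log X_j$ are $s_i$, $t_{i,i+1}$ and $d_j$.

We use the following results of Drinfeld \cite[\S\S4--5]{Dr}; see also~\cite{BN}.
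\begin{itemize}
\item[(D1)] We have $M_{-\mu}(\bfk)=M_\mu(\bfk)$, and $M_1(\QQ)$ contains an even element.
\item[(D2)] The set $M_\mu(\bfk)$ is a torsor under $\GRT_1(\bfk)$. If $\Phi,\Phi'\in M_\mu(\bfk)$ agree in degrees $<n$, then the degree $n$ part of $\Phi'-\Phi$ lies in $\grt(n)\otimes\bfk$. For a given $\Phi$ every element of this module occurs, and $\Phi'$ can be taken even if $\Phi$ and $n$ are even.
\item[(D3)] The group $\GT(\bfk)$ consists of certain pairs $(\lambda,f)$, where $\lambda\in\bfk^\times$ and $f(X,Y)\in\cA$ is group-like without linear terms. Its product is
$$(\lambda,f)(\lambda',f')=\big(\lambda\lambda',\ f'\cdot f(X^{\lambda'},f'^{-1}Y^{\lambda'}f')\big).$$
It acts freely and transitively on the pairs $(\mu,\Phi)$ with $\Phi\in M_\mu(\bfk)$ by
$$(\lambda,f)(\mu,\Phi)=\big(\lambda\mu,\ \Phi\cdot f(e^{\mu A},\Phi^{-1}e^{\mu B}\Phi)\big).$$
\item[(D4)] Each such pair gives a homomorphism $\rho_{\mu,\Phi}$ from $\cB$ to the completion of $(U\ft\otimes\bfk)\rtimes\Sigma_3$, with
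$$X_j\mapsto e^{\mu d_j},\qquad \sigma_i\mapsto\Phi(d_i,t_{i,i+1})^{-1}\,e^{\mu t_{i,i+1}/2}s_i\,\Phi(d_i,t_{i,i+1}).$$
It is an isomorphism.
\end{itemize}

\section{Truncated multiple zeta values}
\label{sec:trunc}

Let $\Theta_{\leq N}$ be the series~(\ref{eq:theta}) of the finite sums
$$\zeta_{\leq N}(-a_1,\dots,-a_k)=\sum_{N\geq n_1>\cdots>n_k>0}n_1^{a_1}\cdots n_k^{a_k}.$$
Since $X^nYX^{-n}=1+\sum_an^a\eta_a$, we have
\begin{equation}
\Theta_{\leq N}=(X^NYX^{-N})\cdots(X^2YX^{-2})(XYX^{-1})=X^N(YX^{-1})^N.
\label{eq:trunc}
\end{equation}
For any $\Theta\in\cU$ define
$$S_i(\Theta)=\Theta(X_{i+1},\sigma_i^2)\,\sigma_i\in\cB,\qquad i=1,2,$$
and abbreviate $S_i(\Theta_{\leq N})$ to $S_i(N)$.

\begin{prop}
For all $M,N\geq0$,
$$S_1(M)\,S_2(M+N)\,S_1(N)=S_2(N)\,S_1(M+N)\,S_2(M).$$
\label{pp:spectral}
\end{prop}
\begin{proof}
The definition of $X_{i+1}$ gives
\begin{equation}
X_{i+1}\sigma_i^{-2}=\sigma_iX_i\sigma_i^{-1}.
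\label{eq:conj}
\end{equation}
So $S_i(N)=X_{i+1}^N\sigma_iX_i^{-N}$ by Eq.~(\ref{eq:trunc}). By the commutation rules, the two sides are
$$X_2^MX_3^{M+N}\sigma_1\sigma_2(X_1X_2)^{-M}\sigma_1X_1^{-N}\quad\text{and}\quad X_3^N\sigma_2(X_2X_3)^M\sigma_1\sigma_2X_1^{-M-N}X_2^{-M}.$$
Both equal $X_2^MX_3^{M+N}\,\sigma_1\sigma_2\sigma_1\,X_1^{-M-N}X_2^{-M}$.
\end{proof}

\section{Yang--Baxter renormalizations}
\label{sec:main}

\subsection{The main definition and theorem}

\begin{defn}
Let $m\in\bfk$. A family $\gzeta$, or its series $\Theta\in\cU$, is a {\bf Yang--Baxter solution with parameter $m$} if $\Theta(1,Y)=Y^m$ and
\begin{equation}
S_1(\Theta)\,S_2(\Theta)\,S_1(\Theta)=S_2(\Theta)\,S_1(\Theta)\,S_2(\Theta).
\label{eq:yb}
\end{equation}
A {\bf Yang--Baxter renormalization} is a solution with $m=\zeta(0)=-1/2$.
\end{defn}

The first condition says that $\gzeta(0,\dots,0)=\binom mk$ in depth $k$, just as $\zeta_{\leq N}(0,\dots,0)=\binom Nk$. The second is a system of polynomial equations of degree at most three in the values of $\gzeta$, with rational coefficients.

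Kummer congruences concern $(1-c^{a+1})\zeta(-a)$, so we need an analogue of this modification in higher depth. For a Yang--Baxter renormalization $\Theta$ put
\begin{equation}
t=x-\Theta\log(XY^{-1})\,\Theta^{-1}.
\label{eq:t}
\end{equation}
Then $t=y+(\text{higher degree})$, so $x$ and $t$ are free topological generators of $\cA$. For $c\in\bfk^\times$ let $[c]$ be the automorphism $x\mapsto cx$, $t\mapsto ct$. We denote by $\gzeta_c$ the family whose series is $[c](\Theta)^{-1}\,\Theta$. Since $t$ and $\eta$ agree to first order in $\eta$, we have $\gzeta_c(-a)=(1-c^{a+1})\gzeta(-a)$.

\begin{theorem}
\begin{enumerate}
\item Eq.~(\ref{eq:fe}) defines a bijection between the $\bfk$-valued Yang--Baxter renormalizations and the associators over $\bfk$. In particular the former are a torsor under $\GRT_1(\bfk)$.
\label{it:ass}
\item If $\lambda=2m+1$ is invertible, the Yang--Baxter solutions with parameter $m$ are in bijection with the elements $g=(\lambda,f)$ of $\GT(\bfk)$, by
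\begin{equation}
\Theta_g=f(X^{-1},Y)^{-1}\,Y^m\,f(XY^{-1},Y).
\label{eq:thetag}
\end{equation}
\label{it:gt}
\item Every Yang--Baxter renormalization satisfies the quasi-shuffle relation and $\gzeta(-a)=\zeta(-a)$. It agrees with the analytic continuation of~(\ref{eq:mzv}), wherever that is defined, if and only if the coefficient of $A^{2j}B$ in its associator vanishes for all $j\geq1$.
\label{it:ana}
\item There is a $\QQ$-valued Yang--Baxter renormalization which agrees with analytic continuation and has the following property. For every prime $p$ and depth $k$ there is $e\geq0$ such that, for every $c\in\ZZ_p^\times$, there is a $\ZZ_p$-valued measure $\nu$ on $\ZZ_p^k$ with
$$p^e\,\gzeta_c(-a_1,\dots,-a_k)=\int n_1^{a_1}\cdots n_k^{a_k}\,d\nu\qquad\text{for all }a_i\geq0.$$
In particular,
$$p^e\,\gzeta_c(-a_1,\dots,-a_k)\equiv p^e\,\gzeta_c(-b_1,\dots,-b_k)\pmod{p^r}$$
whenever $a_i,b_i\geq r\geq 1$ and $a_i\equiv b_i \pmod{(p-1)p^{r-1}}$ for all $i$.
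\label{it:kum}
\end{enumerate}
\label{thm:main}
\end{theorem}
\begin{proof}
Proposition~\ref{pp:constr} constructs the maps in (\ref{it:ass}) and (\ref{it:gt}) and shows that their values are group-like. Theorem~\ref{thm:bij} says that they are bijective. The rest of (\ref{it:ana}) is Proposition~\ref{pp:depth}. Item~(\ref{it:kum}) is proved in Section~\ref{sec:kummer}.
\end{proof}

\subsection{The renormalization attached to an associator}

Let $\Phi\in M_1(\bfk)$. There is a unique Lie series $t=y+\cdots$ with
\begin{equation}
y=\Phi(-x,t)^{-1}\,t\,\Phi(-x,t),
\label{eq:yt}
\end{equation}
as one sees by solving degree by degree. Define
\begin{equation}
\Theta_\Phi=\Phi(x-t,t)^{-1}e^{-t/2}\,\Phi(-x,t)=e^{(x-t)/2}\,\Phi(-x,x-t)\,e^{-x/2}.
\label{eq:thetaphi}
\end{equation}
The two expressions agree by Eq.~(\ref{eq:hex}) with $\mu=-1$ and $(A,B,C)=(-x,t,x-t)$.

\begin{prop}
\begin{enumerate}
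\item $\Theta_\Phi$ is a group-like Yang--Baxter renormalization. It satisfies Eq.~(\ref{eq:fe}), and the series $t$ of Eq.~(\ref{eq:yt}) is that of Eq.~(\ref{eq:t}).
\item For $g=(2m+1,f)\in\GT(\bfk)$, the series $\Theta_g$ is a group-like Yang--Baxter solution with parameter $m$.
\item For $c\in\bfk^\times$, let $g_c(\Phi)\in\GT(\bfk)$ be the element that sends $(1,\Phi)$ to $(c,\Phi(cA,cB))$. Then $\Theta_{g_c(\Phi)}=[c](\Theta_\Phi)^{-1}\Theta_\Phi$.
\end{enumerate}
\label{pp:constr}
\end{prop}
\begin{proof}
The series $\Theta_\Phi$ and $\Theta_g$ are group-like and become $1$ at $y=0$, so they lie in $\cU$. At $x=0$ they become $Y^{-1/2}$ and $Y^m$. Write $\rho=\rho_{1,\Phi}$ and $r_i(P)=\rho(P(X_{i+1},\sigma_i^2))$ for $P\in\cA$.

(1) The element $d_i+d_{i+1}$ commutes with $d_i$ and $t_{i,i+1}$. Hence $\Phi(d_i,t_{i,i+1})=\Phi(-d_{i+1},t_{i,i+1})$. Comparing (D4) with Eq.~(\ref{eq:yt}), we get
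$$r_i(x)=d_{i+1},\qquad r_i(t)=t_{i,i+1},\qquad r_i(x-t)=s_id_is_i.$$
So the first expression in Eq.~(\ref{eq:thetaphi}) gives $\rho(\sigma_i)=r_i(\Theta_\Phi)^{-1}s_i$, that is,
\begin{equation}
\rho(S_i(\Theta_\Phi))=s_i.
\label{eq:si}
\end{equation}
As $\rho$ is injective, Eq.~(\ref{eq:yb}) follows. Next apply $\rho$ to $S_1X_1S_1^{-1}$. By Eqs.~(\ref{eq:conj}) and~(\ref{eq:si}),
$$r_1(\Theta_\Phi XY^{-1}\Theta_\Phi^{-1})=s_1e^{d_1}s_1=r_1(e^{x-t}).$$
The map $r_1$ is injective because $t_{02}$ and $t_{12}$ are free. This proves Eq.~(\ref{eq:t}). Inserting it in the second expression of Eq.~(\ref{eq:thetaphi}) gives Eq.~(\ref{eq:fe}).

(2) Put $f_i=f(X_i,\sigma_i^2)$ and $(\lambda,\Phi')=g(1,\Phi)$. By (D3), $\Phi'(d_i,t_{i,i+1})=\Phi(d_i,t_{i,i+1})\rho(f_i)$. So by (D4),
$$\rho_{\lambda,\Phi'}(\sigma_i)=\rho\big(f_i^{-1}(\sigma_i^2)^m\sigma_if_i\big).$$
We have $f_i=f(X_{i+1}^{-1},\sigma_i^2)$, since $X_iX_{i+1}$ commutes with both arguments. Also $\sigma_if_i=f(X_{i+1}\sigma_i^{-2},\sigma_i^2)\sigma_i$ by Eq.~(\ref{eq:conj}). Thus
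\begin{equation}
\rho(S_i(\Theta_g))=\rho_{\lambda,\Phi'}(\sigma_i),
\label{eq:sg}
\end{equation}
and Eq.~(\ref{eq:yb}) follows from the braid relation.

(3) For $g=g_c(\Phi)$, the right side of Eq.~(\ref{eq:sg}) is obtained from $\rho(\sigma_i)$ by multiplying all generators of $\ft$ by $c$. So for $i=1$ this equation reads $r_1(\Theta_g\Theta_\Phi^{-1})s_1=r_1([c](\Theta_\Phi)^{-1})s_1$.
\end{proof}

\begin{theorem}
The maps $\Phi\mapsto\Theta_\Phi$ and $g\mapsto\Theta_g$ are bijections onto the sets of Yang--Baxter solutions with the corresponding parameter.
\label{thm:bij}
\end{theorem}
The proof occupies Section~\ref{sec:proof}. Before it we relate $\Theta_\Phi$ to the regularized sums and compute its first values.

\subsection{Counterterms}

Replacing $\eta_{a_1}\cdots\eta_{a_k}$ by $\prod_iu_i^{a_i}/a_i!$ identifies $P\in\cU$ with a sequence of power series $P_k(u_1,\dots,u_k)$, $k\geq0$. The product concatenates the variables, and $\partial$ multiplies $P_k$ by $u_1+\cdots+u_k$. Enlarge this algebra by inverting the forms $u_i+\cdots+u_j$. It then contains the series $Z$ with
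$$Z_k=\sum_{n_1>\cdots>n_k>0}e^{n_1u_1+\cdots+n_ku_k}=\prod_{j=1}^k\frac1{e^{-(u_1+\cdots+u_j)}-1}.$$
The partial derivatives of $Z_k$ at $u_i=r_i\varepsilon$ are the directional regularized MZVs of~\cite{GZ} with non-positive arguments. Let $I$ be the unique element with constant term $1$ such that $\partial I=-It$. It is the series of Chen integrals
$$I=\sum_{k\geq0}\int_{\tau_1>\cdots>\tau_k>0}(e^{\tau_1\partial}t)\cdots(e^{\tau_k\partial}t)\,d\tau_1\cdots d\tau_k,$$
where $\int_0^\infty e^{\tau u}d\tau=-1/u$. The next statement is a decomposition of Birkhoff type, with these integrals as the counterterms of the sums.

\begin{prop}
We have $Z=I\,\Theta_\Phi$.
\label{pp:birk}
\end{prop}
\begin{proof}
The series $Z$ is the only solution of $e^{-\partial}Z=ZY$ with constant term $1$. Put $G(\tau)=e^{-\tau(x-t)}e^{\tau x}$, so that $G'=tG-\partial G$. Then $(IG)'=-\partial(IG)$, and hence $IG(\tau)=e^{-\tau\partial}I$. By Eq.~(\ref{eq:t}),
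$$e^{-\partial}(I\Theta_\Phi)=IG(1)\,X^{-1}\Theta_\Phi X=Ie^{-(x-t)}\Theta_\Phi X=I\Theta_\Phi Y.\qedhere$$
\end{proof}

\subsection{Compatibility with analytic continuation}

Write $\Phi=1+\gamma(\ad A)B+\cdots$, omitting terms of degree $\geq2$ in $B$, and let $\gamma^+$ be the even part of the power series $\gamma$. Put
$$\theta(u)=\frac1{e^{-u}-1}+\frac1u=\sum_{a\geq0}\zeta(-a)\frac{u^a}{a!}.$$

\begin{prop}
For $\Theta=\Theta_\Phi$ we have $\Theta_1(u)=\theta(u)$ and
\begin{equation}
\begin{split}
\Theta_2(u,v)={}&\theta(u)\theta(u+v)-\frac{\theta(u+v)-\theta(v)}u\\
&-\frac{\theta(u)+\theta(v)+1}{2(u+v)}+\frac{\gamma^+(u)-\gamma^+(v)}{u+v}.
\end{split}
\label{eq:depth2}
\end{equation}
These values agree with analytic continuation if and only if $\gamma^+=0$.
\label{pp:depth}
\end{prop}
\begin{proof}
By Eq.~(\ref{eq:yt}), the first two components of $t$ are $1$ and $\gamma(-u)-\gamma(-v)-\frac12$. So $I_1=-1/u$, and Proposition~\ref{pp:birk} gives $\Theta_1=\theta$. On the other hand, Eq.~(\ref{eq:thetaphi}) gives $\Theta_1(u)=\gamma(-u)-\gamma(u)-\frac12$. Therefore $\gamma(-u)=\frac12\theta(u)+\frac14+\gamma^+(u)$, and
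$$(u+v)I_2=\frac1u-\frac{\theta(u)-\theta(v)-1}2-\gamma^+(u)+\gamma^+(v).$$
Now $\Theta_2=Z_2-I_2+\theta(v)/u$ is Eq.~(\ref{eq:depth2}).

The series $o=\theta+\frac12$ is odd. So the part of odd degree of $\Theta_2$ is
$$-\frac{o(u)+o(u+v)}2+\frac{\gamma^+(u)-\gamma^+(v)}{u+v}.$$
In depth $\geq2$, analytic continuation defines only the values $\zeta(-a,-b)$ with $a+b$ odd~\cite{AET}. By the Euler--Maclaurin formula~\cite[Eq.~(15)]{AT} these are $-\frac12\zeta(-a-b)$ for $b>0$ and $-\zeta(-a)$ for $b=0$. Their generating series is the first fraction above. Since $\gamma^+(0)=0$, the second vanishes only if $\gamma^+=0$.
\end{proof}

The table shows $\gzeta(-a,-b)$ when $\gamma^+=0$. The entries with $a+b$ even are the same for every associator.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
 &b=0&b=1&b=2&b=3\\\hline
a=0&\frac38&\frac1{24}&-\frac7{720}&-\frac1{240}\\
a=1&\frac1{12}&\frac1{288}&-\frac1{240}&\frac1{840}\\
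a=2&\frac7{720}&-\frac1{240}&0&\frac1{504}\\
a=3&-\frac1{120}&-\frac{19}{10080}&\frac1{504}&\frac1{28800}
\end{array}
$$
The value $1/840$ at $(-1,-3)$ is the one found by Manchon and Paycha~\cite{MP}. Guo and Zhang obtain $83/64512$, so their values do not satisfy Eq.~(\ref{eq:yb}).

\section{The proof of Theorem~\ref{thm:bij}}
\label{sec:proof}

\subsection{Reduction to Proposition~\ref{pp:lin}}

For $\psi(x,y)\in U$ and disjoint sets of strands $P,I,J$, put
$$\psi^{P;I,J}=\psi(t_{P,J}+t_{I,J},\ t_{I,J}).$$

\begin{prop}
Let $\psi\in U$ be homogeneous of degree $n\geq2$. Suppose that $\psi(0,y)=0$ and
\begin{equation}
\psi^{0;1,2}+\psi^{02;1,3}+\psi^{0;2,3}=\psi^{01;2,3}+\psi^{0;1,3}+\psi^{03;1,2}
\label{eq:lin}
\end{equation}
in $U\ft$. Then $\psi=\varphi(-x,x-y)$ with $\varphi\in\grt(n)$.
\label{pp:lin}
\end{prop}

Assume this for the moment. It is a statement of linear algebra over $\QQ$, so it remains true after tensoring with $\bfk$.

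Two solutions $\Theta,\Theta'$ with the same parameter $m$ both begin with $1+my$. Suppose that they agree in degrees $<n$, where $n\geq2$, and let $\psi$ be the degree $n$ part of $\Theta'-\Theta$. Then $\psi(0,y)=0$. The classes of $S_1(\Theta')-S_1(\Theta)$ and $S_2(\Theta')-S_2(\Theta)$ in the $n$-th graded piece of $\cB$ are $\psi^{0;1,2}s_1$ and $\psi^{01;2,3}s_2$. Subtract the two instances of Eq.~(\ref{eq:yb}) and move the permutations to the right. The result is Eq.~(\ref{eq:lin}) multiplied by $s_1s_2s_1$. So $\psi=\varphi(-x,x-y)$ with $\varphi\in\grt(n)\otimes\bfk$.

Now change an associator $\Phi$ by $\varphi\in\grt(n)\otimes\bfk$ and terms of higher degree. Then $t$ changes only in degrees $>n$. By Eq.~(\ref{eq:thetaphi}), $\Theta_\Phi$ changes by $\varphi(-x,x-y)$ and terms of higher degree. With (D2), this shows that $\Phi\mapsto\Theta_\Phi$ is injective. It also shows that if a Yang--Baxter renormalization $\Theta$ agrees with $\Theta_\Phi$ in degrees $<n$, then $\Phi$ can be changed in degrees $\geq n$ to obtain agreement in degree $n$. Starting from a rational associator and passing to the limit, we get $\Theta=\Theta_\Phi$ for some $\Phi$.

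By (D3), for fixed $\lambda\in\bfk^\times$ the set of $f$ with $(\lambda,f)\in\GT(\bfk)$ is nonempty, and the first differences between its elements are as in (D2). Changing $f$ by $\varphi$ changes $\Theta_g$ in degree $n$ by $\varphi(x-y,y)-\varphi(-x,y)$. This equals $-\varphi(-x,x-y)$ by Eq.~(\ref{eq:grt1}). So the same argument applies, and Theorem~\ref{thm:bij} follows.

\subsection{Two lemmas on words}

Call a homogeneous noncommutative polynomial a {\bf symmetric tensor} if the coefficient of each word is unchanged when its letters are rearranged. A Lie polynomial of degree $\geq2$ that is a symmetric tensor is zero, because it vanishes when the letters are made to commute.

\begin{lemma}
Let $W(z_1,z_2,z_3)$ be a homogeneous Lie polynomial which is invariant under permutations of its variables and vanishes at $z_1=0$. Suppose that
$$W(z_0+z_1,z_2,z_3)-W(z_0,z_2,z_3)-W(z_1,z_2,z_3)$$
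is invariant under permutations of $z_0,\dots,z_3$. Then $W=0$.
\label{lem:part}
\end{lemma}
\begin{proof}
Let $N$ be the degree. Each word of $W$ contains all three letters. By symmetry, its coefficient depends only on the unordered partition of $\{1,\dots,N\}$ into the three sets of positions of the letters. Take a word in which $z_0,\dots,z_3$ all occur. Its coefficient in the displayed polynomial is that of the partition obtained by merging the blocks of $z_0$ and $z_1$. So the hypothesis says that all ways of merging two out of four blocks give the same coefficient.

We may therefore split a block in two and then merge any two blocks without changing the coefficient. At most one such move isolates $1$, and at most one more isolates $2$. So every partition has the same coefficient as $\{1\},\{2\},\{3,\dots,N\}$, and $W$ is a symmetric tensor.
\end{proof}

The first step of the next proof is the familiar push invariance of special derivations~\cite{Sc}.

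\begin{lemma}
Let $a,b,c\in\Lie(u,v)$ be homogeneous of degree $\geq2$. If $[u,a]=[v,b]=[u+v,c]$, then $c=0$.
\label{lem:three}
\end{lemma}
\begin{proof}
Say that a polynomial is $u$-invariant if, for all words $r$ and $s$, the words $rus$ and $sur$ have the same coefficient. Define $v$-invariance likewise. An identity $[u,P]=[v,Q]$ between homogeneous polynomials says that $uP-vQ=Pu-Qv$. So $uP-vQ$ is invariant under cyclic rotation of words. Comparing $urus$ with $usur$, and $vrvs$ with $vsvr$, we see that $P$ is $u$-invariant and $Q$ is $v$-invariant.

Apply this to $[u,a]=[v,b]$ and to $[u,a-c]=[v,c]$. It follows that $c$ is both $u$-invariant and $v$-invariant. Hence the words
$$l_1l_2l_3\cdots l_n,\qquad l_2l_3\cdots l_nl_1,\qquad l_3\cdots l_nl_2l_1$$
have the same coefficient in $c$, for any letters $l_i$. These two rearrangements generate the symmetric group, so $c$ is a symmetric tensor.
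\end{proof}

\subsection{The proof of Proposition~\ref{pp:lin}}

We proceed in five steps. The first two give Eq.~(\ref{eq:grt1}). The third introduces an element $w$ which obstructs the pentagon, the fourth shows that $w=0$, and the fifth concludes.

\medskip
\noindent{\bf Step 1: $\psi$ is a Lie polynomial.}
Write $\Delta\psi=1\otimes\psi+\sum\psi'\otimes\psi''$ in $U\otimes U$, with the $\psi'$ linearly independent and of positive degree. Apply $\Delta$ to Eq.~(\ref{eq:lin}) and delete strand $3$ in the first tensor factor. The deletion kills every $(\psi')^{P;i,3}$ and sends $(\psi')^{03;1,2}$ to $(\psi')^{0;1,2}$. The terms with first factor $1$ cancel by Eq.~(\ref{eq:lin}), leaving
$$\sum(\psi')^{0;1,2}\otimes\big((\psi'')^{0;1,2}-(\psi'')^{03;1,2}\big)=0.$$
The elements $t_{02},t_{12},t_{23}$ are free, so no $\psi''$ depends on $x$. Thus $\Delta\psi-\psi\otimes1-1\otimes\psi$ lies in $U\otimes\QQ[y]$. By cocommutativity it lies in $\QQ[y]\otimes\QQ[y]$. It is therefore unchanged by $x\mapsto0$, which kills $\psi$. Hence $\psi$ is primitive.

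Define the Lie polynomial $\varphi$ by $\psi=\varphi(-x,x-y)$. Since $t_{P,I}+t_{P,J}+t_{I,J}$ commutes with its three summands,
$$\psi^{P;I,J}=\varphi(t_{P,I},t_{P,J}).$$
In particular this is zero if one of $P,I,J$ is empty.

\medskip
\noindent{\bf Step 2: $\varphi$ satisfies Eq.~(\ref{eq:grt1}).}
Add Eq.~(\ref{eq:lin}) to its image under the exchange of strands $1$ and $2$. This gives
$$\psi^{0;1,2}+\psi^{0;2,1}=\psi^{03;1,2}+\psi^{03;2,1}.$$
Deleting strand $0$, we find that $\varphi$ is antisymmetric. Deleting strand $0$ in Eq.~(\ref{eq:lin}) gives $\varphi(t_{12},t_{23})=\varphi(t_{12},t_{13})+\varphi(t_{13},t_{23})$, which is the second relation.

\medskip
\noindent{\bf Step 3: a function on subsets.}
We work in $\ft_{01234}$. There are elements $\omega_\pi$, indexed by the orderings $\pi$ of $\{1,2,3,4\}$, such that
\begin{equation}
\omega_{(I,j,i,\dots)}-\omega_{(I,i,j,\dots)}=\psi^{0I;i,j}
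\label{eq:omega}
\end{equation}
whenever two orderings differ by exchanging the two entries that follow an initial segment $I$. Indeed, the right sides only have to add up to zero along the Coxeter relations of $\Sigma_4$. For the involution relations this is antisymmetry. For the commutation relation it holds because $\psi^{0I;i,j}$ depends only on the set $I$. For the braid relations it is Eq.~(\ref{eq:lin}) and its cabling.

For $I\subset\{1,2,3,4\}$ let $\kappa_I$ be the sum of all generators of $\ft_{0I}$. The element $\psi^{0J;i,j}$ commutes with $\kappa_I$ if $I\subset J$ or $I\supset Jij$. Hence
$$q(I)=[\omega_\pi,\kappa_I]$$
is the same for all orderings $\pi$ that begin with the elements of $I$.

Put $D_iq(I)=q(Ii)-q(I)$ for $i\notin I$. These difference operators commute. Compute $q(I)$, $q(Ii)$ and $q(Iij)$ with $\pi=(I,i,j,\dots)$, and compute $q(Ij)$ with $i$ and $j$ exchanged. By Eq.~(\ref{eq:omega}),
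$$D_iD_jq(I)=[\omega_\pi,t_{ij}]+T(t_{0I,j},t_{ij}),\qquad\text{where } T(u,v)=[u,\psi(u+v,v)].$$
Now $\omega_{(I,l,i,j,\dots)}-\omega_{(I,i,j,l,\dots)}=\psi^{0Ii;j,l}+\psi^{0I;i,l}$, and $t_{ij}$ commutes with $\psi^{0I;ij,l}$. So for distinct $i,j,l\notin I$,
\begin{equation}
\begin{split}
D_iD_jD_lq(I)={}&T(t_{0Il,j},t_{ij})-T(t_{0I,j},t_{ij})\\
&+[\psi^{0Ii;j,l}+\psi^{0I;i,l}-\psi^{0I;ij,l},\ t_{ij}].
\end{split}
\label{eq:third}
\end{equation}

Let $w=D_1D_2D_3q(\emptyset)\in\ft$. The left side of Eq.~(\ref{eq:third}) is symmetric in $i,j,l$, so $w$ is invariant under permutations of the strands $1,2,3$. Put $z_i=t_{i2}$. The element
$$E=\psi^{01;2,3}+\psi^{0;1,3}-\psi^{0;12,3}$$
is killed by the deletion of strand $2$. So it lies in the free Lie algebra on $z_0,z_1,z_3$, and so does
\begin{equation}
w=w(z_0,z_1,z_3)=T(z_0+z_3,z_1)-T(z_0,z_1)+[E,z_1].
\label{eq:w}
\end{equation}

\medskip
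\noindent{\bf Step 4: $w=0$.}
The polynomial $w$ is symmetric in $z_1$ and $z_3$. By Eq.~(\ref{eq:third}), $D_1D_2D_3q(\{4\})$ is obtained from $w$ by cabling $0$ to $04$. So computing $D_1D_2D_3D_4q(\emptyset)$ in two ways gives
\begin{equation}
w(z_0+z_4,z_1,z_3)-w(z_0,z_1,z_3)=w(z_0+z_3,z_1,z_4)-w(z_0,z_1,z_4).
\label{eq:fourth}
\end{equation}
Let $W=w-w(0,z_1,z_3)$. Setting $z_0=0$ in Eq.~(\ref{eq:fourth}) shows that $W$ is symmetric in its three variables. Then Eq.~(\ref{eq:fourth}) shows that
$$W(z_0+z_4,z_1,z_3)-W(z_0,z_1,z_3)-W(z_4,z_1,z_3)$$
is invariant under $z_3\leftrightarrow z_4$. It is also invariant under $z_0\leftrightarrow z_4$ and $z_1\leftrightarrow z_3$. By Lemma~\ref{lem:part}, $W=0$. Thus $w$ does not depend on $z_0$.

Let $\mathfrak l=\Lie(z_1,z_3)$. Setting $z_0=0$ and then $z_0=z_3$ in Eq.~(\ref{eq:w}), we obtain
$$w\equiv T(z_3,z_1)\equiv T(2z_3,z_1)-T(z_3,z_1)\pmod{[z_1,\mathfrak l]}.$$
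So the component of $T(z_3,z_1)$ of degree $d$ in $z_3$ lies in $[z_1,\mathfrak l]$ whenever $2^d\neq2$. For $d=1$ it is a multiple of $(\ad z_1)^nz_3$, which also lies there. Hence $w\in[t_{12},\mathfrak l]$.

In degrees $\geq2$ the Lie algebras $\mathfrak l$ and $\ft_{123}$ coincide. As $w$ is invariant under $\Sigma_3$, it also lies in $[t_{23},\mathfrak l]=[z_3,\mathfrak l]$ and in $[t_{13},\mathfrak l]=[z_1+z_3,\mathfrak l]$. By Lemma~\ref{lem:three}, $w=0$.

\medskip
\noindent{\bf Step 5: the pentagon.}
Let $E_0(z_3,z_1)$ be the value of $E$ at $z_0=0$. It is obtained by deleting strand $0$, so $E_0=\psi^{1;2,3}$. Eq.~(\ref{eq:w}) at $z_0=0$ gives $T(u,v)=[v,E_0(u,v)]$. Substituting this in Eq.~(\ref{eq:w}), we find that $z_1$ commutes with
$$E-E_0(z_0+z_3,z_1)+E_0(z_0,z_1).$$
This Lie polynomial has degree $\geq2$, so it is zero. In other words $E=\psi^{1;2,03}-\psi^{1;2,0}$, or
$$\varphi(t_{2,1},t_{1,03})+\varphi(t_{21,0},t_{0,3})=\varphi(t_{1,0},t_{0,3})+\varphi(t_{2,10},t_{10,3})+\varphi(t_{2,1},t_{1,0}).$$
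This is Eq.~(\ref{eq:grt2}) for the strands $2,1,0,3$. The proof of Proposition~\ref{pp:lin} is complete. \qed

\section{The Kummer congruences}
\label{sec:kummer}

It remains to prove Theorem~\ref{thm:main}.(\ref{it:kum}). We first find many associators with the required property at one prime, and then approximate at all primes together.

\subsection{Bounded associators}

Fix a prime $p$ and take $\bfk=\QQ_p$. Give $\cA$ and $\GT(\QQ_p)$ the topology of $p$-adic convergence of each coefficient. Let $\GT_1(\QQ_p)$ be the pro-unipotent subgroup where $\lambda=1$. We say that $h=(1,f)$ {\bf begins with} $\varphi\in\grt(n)\otimes\QQ_p$ if $f=1+\varphi+(\text{degree}>n)$. In that case $h\Phi=\Phi+\varphi+(\text{degree}>n)$ for every associator $\Phi$. By the product formula in (D3), if $g\in\GT(\QQ_p)$ has first component $\lambda$, then $ghg^{-1}$ begins with $\lambda^{-n}\varphi$.

Write $\cA=\QQ_p\langle\langle\xi,\eta\rangle\rangle$ with $\xi=X-1$. Let $e=(e_k)_{k\geq0}$ be a sequence of non-negative integers with $e_0=0$ and $e_j+e_k\leq e_{j+k}$. Let $\cA_e$ be the set of series whose terms of degree $k$ in $\eta$ have coefficients in $p^{-e_k}\ZZ_p$, for all $k$. It is a compact ring. Put
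$$G_e=\{(\lambda,f)\in\GT(\QQ_p)\mid\lambda\in\ZZ_p^\times,\ f\in\cA_e\}.$$

\begin{lemma}
\begin{enumerate}
\item $G_e$ is a compact group.
\item If $h\in G_e\cap\GT_1(\QQ_p)$ and $r\in\QQ_p$, then $h^r\in G_{e'}$ for some $e'$. For $r=1/2$ one can take $e'_k=e_k+2k$.
\item If $g\in G_e$, then the depth $k$ values of $\Theta_g$, multiplied by $p^{e_k}$, are the moments of a $\ZZ_p$-valued measure on $\ZZ_p^k$.
\end{enumerate}
\label{lem:bdd}
\end{lemma}
\begin{proof}
(1) For $g=(\lambda,f)\in G_e$ put $R_g(P)=f\cdot P(X^\lambda,f^{-1}Y^\lambda f)$. Since $f$ becomes $1$ at $\eta=0$, we have $f^{-1}\in\cA_e$. So $R_g$ sends a monomial of degree $k$ in $\eta$ to a series with terms of degree $k+j$ in $\eta$, $j\geq0$, whose coefficients lie in $p^{-e_j}\ZZ_p$. Hence $R_g$ preserves $\cA_e$, and $G_e$ is closed under products by (D3). It is closed in $\ZZ_p^\times\times\cA_e$, and so compact. A compact submonoid of a Hausdorff topological group is a subgroup.

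(2) The operator $R_h-1$ raises the degree in $\eta$. The second component of $h^r$ is $\sum_j\binom rj(R_h-1)^j(1)$, since this holds for integers $r\geq0$ and the coefficients of both sides are polynomials in $r$. Only $j\leq k$ contributes to degree $k$ in $\eta$. The claims follow, because $4^j\binom{1/2}j$ is an integer.

(3) We have $(\lambda-1)/2\in\ZZ_p$. The substitutions in Eq.~(\ref{eq:thetag}) are integral and do not lower the degree in $\eta$. So $\Theta=\Theta_g$ lies in $\cA_e$. Encode $\xi^{j_0}\eta\,\xi^{j_1}\cdots\eta\,\xi^{j_k}$ by the commutative monomial $\xi_0^{j_0}\cdots\xi_k^{j_k}$. The part of $\Theta$ of degree $k$ in $\eta$ then becomes $\Theta_k(u_1,\dots,u_k)$, with $u_i=\log(1+\xi_{i-1})-\log(1+\xi_i)$. The integral substitution $1+\xi_i=\prod_{j>i}(1+T_j)$ shows that
$$p^{e_k}\Theta_k(\log(1+T_1),\dots,\log(1+T_k))\in\ZZ_p[[T_1,\dots,T_k]].$$
This series is $\int\prod_i(1+T_i)^{n_i}d\nu$ for a $\ZZ_p$-valued measure $\nu$. Thus $p^{e_k}\Theta_k=\int e^{n_1u_1+\cdots+n_ku_k}d\nu$.
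\end{proof}

We need the following arithmetic input, in which $G_0$ belongs to the zero sequence.
\begin{itemize}
\item[(G1)] The map $\lambda:G_0\to\ZZ_p^\times$ is surjective.
\item[(G2)] For each $n$, the space $\grt(n)\otimes\QQ_p$ is spanned by those $\varphi$ with which some element of $G_0\cap\GT_1(\QQ_p)$ begins.
\end{itemize}
Indeed, the action of $\mathrm{Gal}(\bar\QQ/\QQ)$ on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$ gives elements $(\lambda,f)$ of $\GT(\QQ_p)$, where $\lambda$ is the cyclotomic character and $f$ lies in the free pro-$p$ group on $X,Y$~\cite{Dr,Ih}. These lie in $G_0$, which gives (G1). By the theorems of Hain--Matsumoto~\cite{HM} and Brown~\cite{Br}, the leading terms of those with $\lambda=1$ span a free Lie algebra over $\QQ_p$ with one generator in each odd degree $\geq3$. By the Deligne--Drinfeld conjecture, proved in~\cite{OA,Wi,Hi}, the spaces $\grt(n)$ have the same dimensions as its graded pieces. This gives (G2).

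Recall the elements $g_c(\Phi)$ of Proposition~\ref{pp:constr}. Rescaling $A$ and $B$ commutes with the action of $\GT$. So $c\mapsto g_c(\Phi)$ is a continuous homomorphism, and
\begin{equation}
g_c(h\Phi)=h\,g_c(\Phi)\,h^{-1}\qquad\text{for }h\in\GT_1(\QQ_p).
\label{eq:gc}
\end{equation}
Let $\iota=(-1,1)\in G_0$. Then $\Phi$ is even if and only if $g_{-1}(\Phi)=\iota$. Call $\Phi\in M_1(\QQ_p)$ {\bf bounded} if it is even and some $G_e$ contains $g_c(\Phi)$ for all $c\in\ZZ_p^\times$. By Eq.~(\ref{eq:gc}), if $\Phi$ is bounded and $h\in\GT_1(\QQ_p)$ lies in some $G_e$ and commutes with $\iota$, then $h\Phi$ is bounded.

Let $K_p$ be the centralizer of $\iota$ in $G_{(2k)}\cap\GT_1(\QQ_p)$. It is a compact group.

\begin{lemma}
\begin{enumerate}
\item For even $n$, the $\varphi$ with which elements of $K_p$ begin form an open subgroup of $\grt(n)\otimes\QQ_p$.
\item Every even element of $M_1(\QQ_p)$ agrees up to any given degree with a bounded associator.
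\end{enumerate}
\label{lem:local}
\end{lemma}
\begin{proof}
For $g\in G_0$ put $\delta=g^{-1}\iota g\iota\in\GT_1(\QQ_p)$ and $g^+=g\,\delta^{1/2}$. Since $\iota\delta\iota=\delta^{-1}$, we have $\iota g^+\iota=g\delta\,\delta^{-1/2}=g^+$. By Lemma~\ref{lem:bdd}, $g^+\in G_{(2k)}$.

(1) Let $h\in G_0$ begin with $\varphi$ of even degree. Then so does $\iota h\iota$, and hence so does $h^+\in K_p$. By (G2), the subgroup in question spans $\grt(n)\otimes\QQ_p$. It is compact, so it is a lattice.

(2) We first construct one bounded associator. Choose $c\in\ZZ_p^\times$ such that $\pm c^{\ZZ}$ is dense in $\ZZ_p^\times$. By (G1), choose $g\in G_0$ with first component $c$. For any associator $\Phi$, the element $g_c(\Phi)(g^+)^{-1}$ lies in $\GT_1(\QQ_p)$. Suppose that it begins with $\varphi'$ of degree $n$. If $h$ begins with $\varphi$ of the same degree, replacing $\Phi$ by $h\Phi$ replaces $\varphi'$ by $\varphi'+(1-c^{-n})\varphi$. As $c^n\neq1$, successive corrections give an associator $\Phi$ with $g_c(\Phi)=g^+$.

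For the same reason, the only element of $\GT_1(\QQ_p)$ commuting with $g^+$ is the identity. This applies to $\iota\,g_{-1}(\Phi)$, so $\Phi$ is even. The compact group $G_{(2k)}$ contains $g_c(\Phi)$ and $g_{-1}(\Phi)$. By continuity $\Phi$ is bounded.

Now suppose that an even associator $\Phi'$ agrees in degrees $<n$ with a bounded $\Phi$. If $n$ is odd they agree in degree $n$. If $n$ is even, by (1) the degree $n$ part of $\Phi'-\Phi$ is a finite sum $\sum r_j\varphi_j$, where $r_j\in\QQ_p$ and some $h_j\in K_p$ begins with $\varphi_j$. The element $h=\prod h_j^{r_j}$ commutes with $\iota$ and lies in some $G_e$ by Lemma~\ref{lem:bdd}. So $h\Phi$ is bounded and agrees with $\Phi'$ in degrees $\leq n$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}.(\ref{it:kum})}

We construct even associators $\Phi^{(n)}\in M_1(\QQ)$ for $n\geq1$, and a bounded associator $\Psi_p\in M_1(\QQ_p)$ for each prime $p$, such that
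\begin{itemize}
\item $\Phi^{(n)}$ agrees with $\Phi^{(n-1)}$ in degrees $<n$;
\item for each $p\leq n$, $\Phi^{(n)}$ agrees in degrees $\leq n$ with an element of $K_p\Psi_p$.
\end{itemize}
Take $\Phi^{(1)}$ from (D1). Suppose that $\Phi^{(n-1)}$ and the $\Psi_p$ with $p<n$ have been chosen. For each such $p$ take an element of $K_p\Psi_p$ of the form
$$\Phi^{(n-1)}+\varphi_p+(\text{degree}>n),\qquad\varphi_p\in\grt(n)\otimes\QQ_p.$$
If $n$ is odd, all the $\varphi_p$ vanish and we put $\Phi^{(n)}=\Phi^{(n-1)}$. If $n$ is even, weak approximation gives $\varphi\in\grt(n)$ such that, for each $p<n$, the difference $\varphi-\varphi_p$ lies in the open subgroup of Lemma~\ref{lem:local}.(1). By (D2) there is an even rational associator $\Phi^{(n)}=\Phi^{(n-1)}+\varphi+(\text{degree}>n)$. It has the second property for all $p<n$. Finally, if $n$ is prime, Lemma~\ref{lem:local}.(2) provides $\Psi_n$.

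The limit $\Phi$ of the $\Phi^{(n)}$ is an even rational associator. For every $p$ it lies in the closure of $K_p\Psi_p$. This set is compact, so $\Phi\in K_p\Psi_p$. Hence $\Phi$ is bounded at every prime.

The renormalization $\Theta_\Phi$ has rational values. Since $\Phi$ is even, it agrees with analytic continuation by Proposition~\ref{pp:depth}. By Proposition~\ref{pp:constr}.(3), the series of $\gzeta_c$ is $\Theta_{g_c(\Phi)}$. So Lemma~\ref{lem:bdd}.(3) gives the measures, with an exponent independent of $c$. The congruences follow because $n^a\equiv n^b\pmod{p^r}$ for all $n\in\ZZ_p$ when $a,b\geq r$ and $a\equiv b\pmod{(p-1)p^{r-1}}$. \qed

\end{document}
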